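\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\textsc{Step #1:} \textit{#2}\medskip}

\begin{document}

\title{Handleslides and complex curves in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the topological knot types of nonsingular complex curves properly embedded in $\C^2$: they are exactly those of ribbon surfaces. We also construct a holomorphic exotic plane, that is, a complex curve in $\C^2$ which is topologically, but not smoothly, equivalent to a line. Both results come from realizing an infinite sequence of handleslides over $R$-links by positive bands.
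\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem in the knot theory of complex curves is to decide which surfaces in $\R^4=\C^2$ can be made holomorphic. We solve this problem for properly embedded surfaces in the topological category. Our method has a parallel in the work of Breen and Zupan \cite{BZ}, who study slice disks in contact topology through the $R$-link formed by the belt circles of a handle decomposition of the $4$-ball. We work with belt circles in infinitely many handle decompositions in succession.

Surfaces in $\R^4$ will be oriented, properly embedded and without boundary. They may be disconnected or of infinite type. Two of them are \emph{topologically} (resp.\ \emph{smoothly}) \emph{equivalent} if some homeomorphism (resp.\ diffeomorphism) of $\R^4$ takes one to the other, preserving all orientations. A smooth surface is \emph{ribbon} if the distance from some point restricts to a Morse function on it with no local maxima.

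\begin{theorem}\label{thm:main}
A locally flat surface in $\R^4$ is topologically equivalent to a nonsingular complex curve in $\C^2$ if and only if it is topologically equivalent to a ribbon surface.
\end{theorem}

\noindent The curves we build need not have the smooth type of the given ribbon surface, even when that surface is a flat plane.

\begin{theorem}\label{thm:exotic}
There is a nonsingular, properly embedded complex curve in $\C^2$ that is topologically, but not smoothly, equivalent to a complex line.
\end{theorem}

\subsection{Context}

Compact pieces of complex curves are well understood. By Rudolph \cite{Ru1} and Boileau and Orevkov \cite{BO}, the surfaces cut from complex curves by a ball are the positively braided ones. This is a strong restriction: such surfaces maximize Euler characteristic for their boundary \cite{KM}, whereas a ribbon surface can be stabilized at will.

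Much less is known about transcendental curves in all of $\C^2$. An algebraic embedding of $\C$ can be straightened \cite{AM}, and the knotting of holomorphic disks and planes is the subject of \cite[Problem 4.102]{Ki}. Baader, Kutzschebauch and Wold \cite{BKW} found knotted proper holomorphic disks by intersecting algebraic curves with the Fatou--Bieberbach domains of Globevnik \cite{Gl}. Hayden \cite{Ha} used the same device to find pairs of curves that are topologically but not smoothly equivalent. These examples are interiors of compact positively braided surfaces, so their links at infinity are quasipositive. By Theorem~\ref{thm:main}, no such restriction holds in general.

\begin{corollary}\label{cor:links}
Let $\Sigma\subset B^4$ be a pushed-in Seifert surface, with no closed components, of any oriented link. Then $\inte(B^4,\Sigma)$ is homeomorphic to $(\C^2,C)$ for a nonsingular complex curve $C$. The same holds for every ribbon disk.
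\end{corollary}

An \emph{exotic plane} is a smooth surface in $\R^4$ that is topologically but not smoothly equivalent to $\R^2$. Gompf \cite{Go2} constructed many of these, and Teng \cite{Te} gave Lagrangian and symplectic examples. To our knowledge, the existence of a holomorphic one was open. Theorem~\ref{thm:exotic} settles it.

\begin{remark}
Theorem~\ref{thm:main} is false in the smooth category. Let $\Sigma$ be a genus one Seifert surface for the unknot. If $\inte\Sigma$ were smoothly equivalent to a complex curve, we could lower the genus of that curve inside a large round ball, contradicting \cite{KM}. We also note that we do not control the conformal type of our curves. In particular, we do not decide whether $\C$ has a knotted proper holomorphic embedding.
\end{remark}

\subsection{Quasipositive surfaces of infinite type}

The proof has an analytic half and a topological half. They meet in the following notion, whose terms are explained in Section~\ref{sec:background}.

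\begin{definition}
A surface in $\R^4$ is \emph{quasipositive} if it is diffeomorphic, as a pair, to the limit of a sequence of braided pairs, each extending the previous one.
\end{definition}

\begin{theorem}\label{thm:realize}
Every quasipositive surface in $\R^4$ is smoothly equivalent to a nonsingular complex curve in $\C^2$.
\end{theorem}

\noindent The proof alternates Rudolph's approximation argument \cite{Ru1} with shears of the kind used by Stens{\o}nes \cite{St} and Globevnik \cite{Gl}.

\subsection{Handleslides over $R$-links}

Suppose $B^4$ is built from handles of index at most two. The belt circles of the $2$-handles form an \emph{$R$-link}, meaning that surgery on them gives a connected sum of copies of $S^1\times S^2$. In \cite[\S\S3--4]{BZ}, changes of the handle structure are recorded by adding split unknots and sliding over this link. A slide is a band sum with a parallel co-core, and the delicate question is whether the band suits the contact structure.

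For us, each saddle of a ribbon surface contributes a $2$-handle. With some framing this handle gives positive bands, but that framing is usually the wrong one. We show that it can be corrected by sliding the strands of the saddle over the belt circle, at the price of a double point in the core of the handle. The bands of these slides can themselves be made positive, again with the wrong framing, and so the process repeats. In the limit the $2$-handle has become a Casson handle.

\begin{theorem}\label{thm:qp}
Every ribbon surface in $\R^4$ is topologically equivalent to a quasipositive surface.
\end{theorem}

\noindent The idea of absorbing framing defects into Casson handles is due to Gompf \cite{Go1}, who used it to characterize Stein surfaces up to homeomorphism. Here we must also arrange that the resulting manifold is exhausted by bidisks in which the surface is braided.

\subsection{Organization}
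Section~\ref{sec:background} fixes notation and states the results we quote. Section~\ref{sec:slides} relates handleslides to kinky handles, and Section~\ref{sec:bands} puts these slides in braided position. Theorem~\ref{thm:qp} is proved in Section~\ref{sec:ribbon}, Theorems~\ref{thm:realize} and~\ref{thm:main} in Section~\ref{sec:curves}, and Theorem~\ref{thm:exotic} in Section~\ref{sec:exotic}.

\section{Background}\label{sec:background}

\subsection{Pairs and limits}

A \emph{pair} $(W,S)$ is a compact oriented smooth $4$-manifold with a properly embedded oriented surface. We often drop $S$ from the notation, and we round corners without comment. An inclusion of pairs $(W,S)\subset(W',S')$ has codimension zero and satisfies $S'\cap W=S$. The \emph{limit} of a sequence $W_0\subset W_1\subset\cdots$ is the open pair $\bigcup_n\inte W_n$. By isotopy extension, its diffeomorphism type is unchanged if we add collars or vary the inclusions by isotopies of pairs.

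A handle is \emph{plain} if it is attached away from $\partial S$ and leaves $S$ unchanged. A \emph{birth} is a boundary connected sum with the unknotted pair $(B^4,D^2)$, taken away from the surfaces.

Let $R$ be a disk, $E\subset\inte R$ a finite set, and $I$ an interval. A \emph{cabled handle} is a $1$-handle
\[
H=(I\times I\times R,\ I\times I\times E)
\]
attached along its two \emph{feet} $\partial I\times I\times R$, compatibly with both orientations. Thus $H$ is the product of an interval and a trivial tangle. Its belt sphere meets the boundary link in $2|E|$ points. If $|E|=1$ we call $H$ a \emph{band handle}.

Given cabled handles $H_1,\dots,H_k$, a \emph{dual system} is a collection of disjoint framed circles $c_1,\dots,c_k$ in the boundary, missing the link, such that $c_i$ crosses the belt sphere of $H_i$ once and misses the others. Attaching plain $2$-handles along a dual system cancels the $H_i$ in the ambient manifold. In particular, a \emph{saddle} of a surface is a band handle together with a dual $2$-handle. Changing the framing of this $2$-handle by one puts a full twist in the band of the saddle.

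\subsection{Braided pairs}

A \emph{braided pair} is a pair $(\Delta\times G,S)$, with $\Delta$ and $G$ closed disks and $S\subset\Delta\times\inte G$, such that $S\to\Delta$ is an orientation-preserving branched covering. The branch points must be interior, and modeled on $w^2=z$ in oriented fibered coordinates. These are Rudolph's positively braided surfaces \cite{Ru2}. The link $\partial S$ is a closed braid. It meets each \emph{page} $\{z\}\times G$, $z\in\partial\Delta$, in finitely many \emph{punctures}.

A braided pair $(\Delta'\times G',S')$ \emph{extends} $(\Delta\times G,S)$ if $\Delta\subset\Delta'$, $G\subset G'$, and the part of $S'$ over $\Delta$ consists of $S$ and some horizontal disks $\Delta\times\{p\}$ with $p\notin G$.

A Lagrangian surface with no closed components can be perturbed to a symplectic one, with any prescribed orientation and with positively transverse boundary \cite{El}, \cite[Lemma 4.1]{CGHS}. Combining this with \cite{BO} gives the following.

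\begin{theorem}[\cite{El,BO}]\label{thm:BO}
Let $S\subset B^4$ be an oriented Lagrangian surface with Legendrian boundary and no closed components. Then $(B^4,S)$ is diffeomorphic to a braided pair.
\end{theorem}

\subsection{Casson handles}

We follow \cite{Ca} and \cite[\S\S6.1, 9.3]{GS}. A \emph{kinky handle} is a $2$-handle with self-plumbings, or \emph{kinks}, each of which has a sign. In a Kirby diagram, attaching a kinky handle along a framed circle $c$ means attaching a $2$-handle along $c$ and adding one dotted circle for each kink. The dotted circle is an untwisted Whitehead double of a meridian of $c$, and its clasp records the sign. The $0$-framed meridians of the dotted circles are the \emph{accessory circles}.

Attaching further kinky handles along the accessory circles, finitely many times, gives a \emph{tower}. Continuing forever and discarding the boundary outside the attaching region gives a \emph{Casson handle}. Let $CH^+$ (resp.\ $CH^-$) be the Casson handle with a single positive (resp.\ negative) kink at each stage. If every kinky handle in a tower has a positive kink, then the tower embeds in $CH^+$, respecting the framed attaching circle. The same holds for negative kinks and $CH^-$.

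\begin{theorem}[\cite{Fr}]\label{thm:freedman}
Every Casson handle is homeomorphic to $D^2\times\R^2$ relative to its attaching region.
\end{theorem}

We also need the exotic $\R^4$ of Bi\v{z}aca and Gompf, in the form supplied by its construction from an $h$-cobordism; see \cite[Theorems 9.3.1 and 9.3.8]{GS} and their proofs.

\begin{theorem}[\cite{BG}]\label{thm:BG}
Let $X$ be the exterior of the standard ribbon disk for the $(-3,-3,3)$ pretzel knot, and attach $CH^+$ to $X$ along a $0$-framed meridian. Then some compact subset of $\inte X$ lies in no smoothly embedded $4$-ball in $\inte(X\cup CH^+)$.
\end{theorem}

\section{Handleslides and kinky handles}\label{sec:slides}

Let $N$ be a pair containing a cabled handle $H$ with dual circle $c$. Remove a small disk around $c$ from a belt sphere of $H$. We call the remaining disk $D$ a \emph{cross-section} of $H$. It meets the boundary link in a finite set $Z$, and $\partial D$ is a meridian of $c$. Orient $c$, and orient $\partial D$ so that it links $c$ positively.

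\begin{definition}\label{def:slide}
A \emph{slide} at $D$ is the following modification of $N$. Choose another meridian $\mu$ of $c$. Identify a tubular neighborhood of $\mu$ with $S^1\times D$, using the $0$-framing, and perform $|Z|$ births with boundary $S^1\times Z$. Then attach a cabled handle joining a product neighborhood of $D$ to a product neighborhood of $\{\mathrm{pt}\}\times D$, by the identity of $D$. The identification and the orientations of the new disks must be compatible with this handle.

The \emph{sign} of the slide is $+1$ if $c$ and $\{\mathrm{pt}\}\times\partial D$ link $\mu$ with the same sign, and $-1$ otherwise.
\end{definition}

Once a $2$-handle is attached along $c$, the circle $\mu$ is isotopic to its belt circle and the new disks are parallel co-cores. The new cabled handle thus carries the bands that slide each strand through $D$ over this belt circle. We leave that handle uncanceled.

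\begin{lemma}\label{lem:kink}
Perform slides of signs $\ve_1,\dots,\ve_r$ at disjoint cross-sections of $H$, and attach a plain $2$-handle along $c$ with framing $f$. The result is diffeomorphic, as a pair containing $N$, to $N$ with a kinky handle attached along $c$ with framing $f+2\sum_j\ve_j$. Moreover:
\begin{enumerate}
\item there is one kink for each slide, and slides of opposite signs give kinks of opposite signs;
\item the accessory circles form a dual system for the new cabled handles;
\item the new belt spheres lie in the union of $H$ and the kinky handle.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one slide, of sign $\ve$. Regard its births as a single $0$-handle $(D^2\times D,\,D^2\times Z)$, joined to $N$ by a plain $1$-handle $y$ whose first foot is next to $c$. The attaching circle of the $2$-handle passes through $\mu$. It is therefore the band sum of the original $c$ with $\ve(\{\mathrm{pt}\}\times\partial D)$, along a band $\beta$ that runs once over $y$.

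The new cabled handle cancels this $0$-handle as a pair, since their union is a collar on the foot at $D$. The cancellation takes $\{\mathrm{pt}\}\times D$ to $D$, and leaves the second foot of $y$ next to $\partial D$. We are left with the original surface in $N$, the plain $1$-handle $y$, and a plain $2$-handle attached along
\[
c'=c\,\#_\beta\,(\ve\,\partial D).
\]
Its framing is the band sum of the framing $f$ on $c$ and the framing that $D$ induces on $\partial D$.

Now $\partial D$ is a $0$-framed meridian of $c$. Move the first foot of $y$ along $c$ until it is near $D$, and draw $y$ as a dotted circle $u$ around $\beta$. Full twists in $\beta$ can be removed by rotating a foot of $y$. Hence, inside a tubular neighborhood of $c$, the circle $c'$ is the core with one small clasp, and $c'\cup u$ is a Whitehead link. This is the diagram of a kink. Changing $\ve$ reflects the picture, which proves (1). The framing of $c'$ is $f+0+2\operatorname{lk}(c,\ve\,\partial D)=f+2\ve$.

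After the cancellation, the belt sphere of the cabled handle bounds a regular neighborhood of the union of $D$, the second foot of $y$, and the part of $\beta$ between them. This gives (3). The accessory circle is a small meridian of $u$. It misses $D$ and $\beta$ and passes once over $y$, so it crosses this sphere exactly once. Different slides give disjoint copies of this picture, which proves (2) and the framing formula.
\end{proof}

\section{Cabled band sums}\label{sec:bands}

Throughout this section $B=(\Delta\times G,S)$ is a braided pair.

\begin{definition}
A cabled handle on $B$ is \emph{braided} if the following hold.
\begin{enumerate}
\item Its feet are $I\times R$ and $I'\times R'$, where $I,I'\subset\partial\Delta$ are arcs over which the braid is constant and $R,R'\subset\inte G$ are disks.
\item It identifies these feet by the product of an orientation-reversing map $I\to I'$ and an orientation-preserving map $\varphi\colon R\to R'$.
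\end{enumerate}
\end{definition}

\noindent Every band handle is braided after an isotopy. The aim of the section is the following inductive step.

\begin{proposition}\label{prop:step}
Let $N$ be obtained from $B$ by attaching finitely many braided handles, and let $c_1,\dots,c_k$ be a dual system. One can attach kinky handles along the framed circles $c_i$, each with kinks of both signs, so that the resulting pair $N'$ has these properties:
\begin{enumerate}
\item there is an extension $B'$ of $B$ with $N\subset B'\subset N'$;
\item $N'$ is obtained from $B'$ by attaching braided handles, for which the accessory circles form a dual system;
\item the belt spheres of these handles lie in the old cabled handles and the kinky handles.
\end{enumerate}
\end{proposition}

\subsection{The local model}

Suppose first that both feet of a braided handle $H$ lie over the same arc $I$. Let $E$ be the set of punctures in $R$, and fix $x\in\partial R$. Let $\gamma\subset G$ be an arc from $x$ to $\varphi(x)$ whose interior misses $R$, $R'$ and the punctures. Close up $\gamma$ to a circle $c$ by running over $H$ at the point $x$.

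\begin{lemma}\label{lem:model}
For a certain framing of $c$, attaching $H$ and a plain $2$-handle along $c$ gives an extension of $B$. Its boundary differs from that of $B$ by a braid $b$ in a ball $Q=I^*\times G_0$, where $G_0$ is a disk neighborhood of $R\cup\gamma\cup R'$.

The braid $b$ is a positive crossing along $\gamma$, with both strands cabled by $E$. The ball $Q$ is a product neighborhood of a cross-section $D$ of $H$, and $D$ cuts across the half-twisted band of the crossing.
\end{lemma}

\begin{proof}
Let $U=\{|\re z|,|\im z|\le1\}$ and $G_0=\{|\re w|,|\im w|\le2\}$. Call the side $\re z=1$ of $U$ the \emph{wall}, and let $I^*$ be the union of the other three sides. For small $\delta>0$, identify $R$ with $\{|u|\le\delta\}$ so that $x=-\delta$. In $U\times G_0$ put $u=w^2-z$, and set
\[
\mathcal T=\{|u|\le\delta\},\qquad S_E=\{u\in E\}.
\]
Over $z=1$ the tube $\mathcal T$ consists of two disks exchanged by $w\mapsto-w$, and their points $u=-\delta$ are joined by a real segment. Since $\varphi$ preserves orientation, we can embed $G_0$ in $G$ so that these disks, this involution and this segment become $R$, $R'$, $\varphi$ and $\gamma$.

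Glue $U$ to $\Delta$ by identifying the wall with $I$, using $u$ to trivialize the two disks over the wall. Continue $S$ by $S_E$ in $U\times G_0$, and horizontally elsewhere. The new branch points are $(z,w)=(-u,0)$ for $u\in E$, so this is an extension.

In the coordinates $(w,u)$, the pair $(\mathcal T,S_E)$ is the product of a disk with $(R,E)$. It meets the wall in the two feet, and so it is the handle $H$. The function $-\re z=\re u-\re w^2$ has two critical points on $\{|u|=\delta\}$, at $w=0$ and $u=\pm\delta$. Relative to the union of the wall and $\mathcal T$, only the point $u=-\delta$ contributes a handle, since only there does the gradient point into $\mathcal T$. It contributes a $2$-handle whose core is the real region $\{w^2+\delta\le z\le1\}$. The boundary of this region is $c$.

Over $I^*$, the curve $u=0$ is a positive crossing and $S_E$ is its cable. The $3$-ball $\{\re w=0\}$ meets $\mathcal T$ in a co-core, and meets the wall in a disk that $\gamma$ crosses once. The rest of its boundary, $D=I^*\times\{\re w=0\}$, is therefore a cross-section. Finally, $\re w$ is strictly monotone along each strand of $b$, so $Q$ is a product neighborhood of $D$.
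\end{proof}

\subsection{Arbitrary dual circles}

\begin{lemma}\label{lem:chain}
Let $N$ and $c_1,\dots,c_k$ be as in Proposition~\ref{prop:step}. Each $c_i$ has two consecutive framings such that attaching plain $2$-handles, with either choice for each $i$, gives an extension of $B$. For any $r$, this extension can be presented so that each cabled handle and its $2$-handle are subdivided into at least $r$ copies of the local model.
\end{lemma}

\begin{proof}
Make the feet thin, and place them over disjoint arcs of $\partial\Delta$. We may assume that each $c_i$ runs over its handle at a point $x\in\partial R$. The rest of $c_i$ is an arc in $\partial B$ from $x$ to $\varphi(x)$.

\step{1}{Put the arcs in pages.}

We use the usual construction of arc presentations \cite{Cr}. Take $G$ to be a square, push the arcs into $\partial\Delta\times\inte G$, and project to an annulus by forgetting the height in $G$. After a fiber-preserving isotopy, each disk $R$ or $R'$ is round with no punctures above or below it, and its marked point is leftmost. Push the arcs off the shadows of the feet.

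Now make their projections rectilinear, with radial and angular segments. We can arrange that only radial segments cross the braid, and that the angular segment is on top wherever two segments cross. Each angular segment can then be lifted to the top side of $G$ and straightened to a chord of a disk $\Delta\times\{p\}$, with $p\in\partial G$. Each arc has become a sequence $\gamma_0,\dots,\gamma_\ell$ of arcs in pages, joined by chords over points $p_1,\dots,p_\ell\in\partial G$. We take all of these pages and points to be distinct.

\step{2}{Build a chain of local models.}

Enlarge $G$. Just outside each $p_j$ place a copy $R_j$ of $(R,E,x)$, with its marked point facing $p_j$, and add horizontal disks over the copies of $E$. Put $R_0=R$ and $R_{\ell+1}=R'$, the latter identified with $R$ by $\varphi$. Prolong $\gamma_j$ to join the marked points of $R_j$ and $R_{j+1}$, and apply Lemma~\ref{lem:model} to each $\gamma_j$. This gives an extension of $B$.

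In terms of handles, we have added the $0$-handles $\Delta\times R_j$, plain $1$-handles joining them to $B$, and $\ell+1$ cabled handles with their $2$-handles. The $0$-handles and cabled handles together form the product of a long strip with $(R,E)$, which is the original handle. The $j$th plain $1$-handle is crossed once by each of two consecutive $2$-handles, and by no others. These handles therefore merge into a single $2$-handle. Its attaching circle follows the arcs $\gamma_j$ and the chords, and returns along the long strip at $x$. This circle is $c_i$, with some framing.

\step{3}{Subdivide.}

Push an interior point of some $\gamma=\gamma_j$ out to $\partial G$ within its page. This splits $\gamma$ into arcs $\gamma'$ and $\gamma''$, which we may place in nearby pages in either order. We claim that one order preserves the framing obtained in Step~2, and the other changes it by $\pm1$.

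The framing does not depend on $E$, so let $E$ be a point. The chain is then an ordinary band, and we need only compare its twisting in the three cases. The arcs $\gamma,\gamma',\gamma''$ bound a triangle containing no punctures. Close up each local picture to an annulus by one more positive band along $\gamma$. The boundaries are the closures of $\sigma_1^2$ before subdividing, and of
\[
\sigma_1\cdot(\sigma_2\sigma_1\sigma_2^{-1})\cdot\sigma_2
\qquad\text{and}\qquad
\sigma_1\cdot\sigma_2\cdot(\sigma_2\sigma_1\sigma_2^{-1})
\]
afterwards. Their linking numbers are $1$, $1$ and $2$, which proves the claim. Use the second kind of subdivision at most once, and the first kind as often as needed.
\end{proof}

\subsection{Slides in braided position}

\begin{lemma}\label{lem:braidedslide}
At any collection of the local models in Lemma~\ref{lem:chain}, slides of any prescribed signs can be performed so that the births give an extension of $B$ and the new cabled handles are braided. The framings of the $2$-handles are unchanged.
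\end{lemma}

\begin{proof}
The construction takes place near one page, so we treat a single local model, with the notation of Lemma~\ref{lem:model}. We first work before $U$ is attached. The braid is then constant over an arc containing three disjoint arcs $I^+,I,I^-$, in this order.

Choose a properly embedded arc $\alpha\subset G$ that crosses $\gamma$ once and misses $R$, $R'$ and the punctures. Enlarge $G$. Choose an orientation-preserving embedding $\iota$ of $G_0$ that takes $R$ and $R'$ to disks just beyond the ends of $\alpha$, takes $\gamma$ to the prolonged arc $\alpha$, and has image a thin neighborhood of these. Add horizontal disks over the images of the punctures in $R\cup R'$.

By a braid isotopy over a collar of $\partial\Delta$, make the new strands form $\iota(b)$ over $I^+$ and $\iota(b)^{-1}$ over $I^-$, and keep them constant elsewhere. Over $I$ they lie outside $G_0$. We can therefore attach $U$ exactly as before, and we obtain an extension.

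We next identify the new strands. If $E$ is a point, they bound an annulus $A$ made of two disks and two oppositely half-twisted bands along $\alpha$. This annulus is untwisted. Its core $\mu$ bounds the disk swept out by $\alpha$ between $I^+$ and $I^-$, which misses the old braid and meets $\gamma$ once. So $\mu$ is a meridian of the attaching circle of the $2$-handle. For general $E$, the new strands are cables of the two components of $\partial A$. The cables are $0$-framed, since any twisting in $\iota(b)$ is undone in $\iota(b)^{-1}$. The new strands are thus $2|E|$ parallel $0$-framed copies of $\mu$, bounding boundary-parallel disks. These are the births of Definition~\ref{def:slide}.

Let $\rho\colon Q\to I^-\times\iota(G_0)$ be the product of $\iota$ and an orientation-reversing map $I^*\to I^-$. It takes $b$ to $\iota(b)^{-1}$. By the last statement of Lemma~\ref{lem:model}, it takes $D$ to a meridian disk of a tubular neighborhood of $A$. Hence the cabled handle that joins $Q$ to $\rho(Q)$ by $\rho$ completes a slide. Reversing the direction of $\alpha$ reverses the co-orientation of $\rho(D)$ along $\mu$, and so changes the sign of the slide.

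Finally, the tangle in $Q$ is a braid, so $Q$ is also a product neighborhood of a disk in a page. Shrink $I^*$ to a short arc, and shrink $I^-$ correspondingly. The handle is now braided.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $g_i$ be the given framing of $c_i$. Of the two framings in Lemma~\ref{lem:chain}, let $f_i$ be the one with $g_i-f_i$ even. Write $g_i-f_i=2\sum_j\ve_{ij}$, where $\ve_{ij}=\pm1$ and both signs occur. Choose the chains long enough to have a local model for each $\ve_{ij}$, and apply Lemma~\ref{lem:braidedslide}. This gives an extension $B'$ with braided handles attached. Lemma~\ref{lem:kink} identifies the result with $N$ together with kinky handles attached with framings $g_i$, and gives the remaining assertions.
\end{proof}

\section{Ribbon surfaces}\label{sec:ribbon}

Let $M_0$ be a braided pair, and let $M_n$ be obtained from $M_{n-1}$ by a birth, by a saddle, or by doing nothing. Write a saddle as a band handle $H_n$ and a $2$-handle $h_n$ attached along a dual circle $c_n$.

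We may assume that each move takes place away from all earlier $H_i\cup h_i$. Indeed, the part of the boundary lying in $H_i\cup h_i$ is a product neighborhood of a cross-section. Feet can be moved out of it along the link, and points where a circle meets the cross-section can be pushed off its edge. Let $N_n$ be $M_n$ with the $2$-handles $h_i$ removed.

\begin{proposition}\label{prop:casson}
There are Casson handles $CH_i$, attached along the framed circles $c_i$, such that
\[
\Omega=\bigcup_n\inte\Big(N_n\cup\bigcup_{i\le n}CH_i\Big)
\]
is the limit of a sequence of extensions of $M_0$. Every kinky handle in them has kinks of both signs.
\end{proposition}

\begin{proof}
We construct pairs $W_n$, each consisting of $N_n$ and towers on the circles $c_i$ with $i<n$. The \emph{free circles} of $W_n$ are the accessory circles at the tops of these towers, together with $c_n$ if the $n$th move is a saddle. We maintain three conditions:
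\begin{enumerate}
\item $W_n$ is a braided pair $B_n$ with braided handles attached;
\item the free circles form a dual system for these handles;
\item their belt spheres lie in the handles $H_i$ and the towers.
\end{enumerate}

Start with $W_0=B_0=M_0$. Given $W_n$, apply Proposition~\ref{prop:step} to its free circles. This adds a stage to every tower. Then perform the next birth, or attach $H_{n+1}$, to obtain $W_{n+1}$. A birth is an extension, and a band handle can be made braided. The new move and the circle $c_{n+1}$ miss the earlier $H_i$ and the towers. They therefore miss all the other belt spheres and free circles, so the three conditions persist.

By construction $B_{n+1}$ extends $B_n$, and $B_n\subset W_n\subset B_{n+1}$. The two sequences have the same limit, and the limit of the $W_n$ is $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qp}]
Let $F$ be a ribbon surface. Morse theory for the distance function presents $(\R^4,F)$ as the limit of a sequence $M_n$ as above, with $M_0=(B^4,\emptyset)$. By Theorem~\ref{thm:freedman}, each $CH_i$ is homeomorphic to the open handle $h_i$ relative to its attaching region. Together with the identity on each $N_n$, these maps give a homeomorphism of pairs from $\Omega$ to $(\R^4,F)$. The ambient manifold of $\Omega$ is an increasing union of smooth balls, hence is diffeomorphic to $\R^4$. Its surface is quasipositive by Proposition~\ref{prop:casson}.
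\end{proof}

\section{Complex curves}\label{sec:curves}

Our construction will change the braiding of the surface at each step. We therefore begin by describing extensions in a way that uses only a small part of the braiding.

A \emph{marking} of a pair $(W,S)$ is an oriented disk $\Pi\subset\partial W$ that meets $\partial S$ positively and transversely, in its interior. Marked pairs admit two moves.
\begin{itemize}
\item A \emph{marked birth} is a boundary connected sum with $(\Delta\times D^2,\Delta\times\{0\})$, marked by a page. The sum is taken at boundary points of the markings, which are joined.
\item A \emph{positive band} along an arc $\gamma\subset\Pi$ between two punctures is the model of Lemma~\ref{lem:model} with $E=\{0\}$, attached along a copy of $\gamma$ just in front of $\Pi$.
\end{itemize}
If braided pairs are marked by pages, every extension is a finite sequence of these moves followed by a collar. To see this, first add the horizontal disks. Then enlarge the base across one branch value at a time, moving the arc along which it is enlarged around $\partial\Delta$ to the marked page.

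\begin{definition}
A \emph{stage} of radius $a$ consists of the bidisk $K=\{|z|,|w|\le a\}$, a nonsingular closed complex curve $C$ in a neighborhood of $K$, and a marking $\Pi$ of $(K,C\cap K)$. We require that $C\cap\partial K\subset\{|w|<a\}$, that $z|_C$ has no critical points on $\partial K$, and that $\Pi$ lies in a page $\{z=\mathrm{const}\}$. We also allow the roles of $z$ and $w$ to be exchanged.
\end{definition}

\begin{lemma}\label{lem:stage}
Fix a stage $(K,C,\Pi)$ and one of the two moves. There are stages $(K',C',\Pi')$ of arbitrarily large radius, with $C'$ arbitrarily $C^1$-close to $C$ on a fixed neighborhood of $K$, such that the marked pair $K'$ is obtained from $K$ by that move and a collar.
\end{lemma}

\begin{proof}
Choose $a_1$ slightly larger than $a$. Over $\Delta=\{|z|\le a_1\}$, the curve $C$ is the regular zero set of a monic polynomial $F(z,w)$ in $w$ with holomorphic coefficients. Move $\Pi$ to a page over $\partial\Delta$.

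\step{1}{Perform the move.}

For a marked birth, multiply $F$ by $w-M$ with $M$ large. Enlarge $\Pi$ along a path in its page to include the new root.

For a positive band along $\gamma$, attach a radial segment $J$ to $\Delta$ just in front of the marked page. At the far end of $J$ attach a small closed disk $U$, with center $z_*$. Over $U$ define
\[
F=F_0(w)\big(w^2-(z-z_*)\big),
\]
where $F_0$ is monic of the appropriate degree, with simple roots far from $0$. Over $J$, move the roots by an isotopy of the plane that takes $\gamma$ to the segment between the roots of the quadratic factor, and takes the other roots to those of $F_0$.

By Mergelyan's theorem, the coefficients of $F$ are uniformly approximable on $\Delta\cup J\cup U$ by polynomials in $z$. A close approximation $F_1$ defines a nonsingular curve over this set. It has exactly one branch point over $J\cup U$, and that point is simple with vanishing arc $\gamma$. So over a thin neighborhood $\Delta'$ of $\Delta\cup J\cup U$, bounded by a real-analytic Jordan curve, it realizes the positive band.

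Let $\psi\colon\Delta\to\Delta'$ be the Riemann map with $\psi(0)=0$ and $\psi'(0)>0$. As $\Delta'$ shrinks, $\psi$ tends to the identity on compact subsets of $\inte\Delta$, by the Carath\'eodory kernel theorem. Replace $F$ by $F_1(\psi(z),w)$.

In both cases we now have a nonsingular curve $C_1$ over $\Delta$ that realizes the move and is close to $C$ near $K$. Choose $b>a_1$ so that $C_1$ and the marking lie in $\{|w|<b\}$. Choose $r_1<r<a_1$, both close to $a_1$, so that $C_1$ is unbranched over $r_1\le|z|\le a_1$. Move the marking to the boundary of
\[
K_1=\{|z|\le r_1,\ |w|\le2b\}.
\]

\step{2}{Enlarge the bidisk.}

Fix any $a'>2b$, and let $K'$ be the bidisk of radius $a'$. For large $n$, put
\[
w'=w+(z/r)^n,\qquad\Phi(z,w)=(z,w'),\qquad C'=\Phi(C_1).
\]
As $n\to\infty$, the automorphism $\Phi$ tends to the identity on $K_1$. On $C_1\cap\{|w'|\le a'+1\}$ we have $|z|\le r(a'+b+1)^{1/n}<a_1$. Hence $C'$ is closed in a neighborhood of $K'$, and it meets $\partial K'$ only where $|w'|=a'$ and $|z|<a'$. At these points $|z|$ is close to $r$ and $dw'/dz$ is of order $n$ along $C_1$. So $C'$ satisfies the conditions for a stage, with the coordinates exchanged.

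We claim that $V=\Phi^{-1}(K')$ is obtained from $K_1$ by adding a collar of pairs. Choose a bounded smooth function $\eta(z,w)$, supported in $\{|w|<b\}$, such that the vector field $\dot z=z$, $\dot w=\eta$ is tangent to $C_1$ over $r_1\le|z|\le a_1$. Choose a cutoff $\chi$, with values in $[0,1]$, equal to $0$ on $[0,b]$ and to $1$ on $[2b,\infty)$. Consider the vector field
\[
\dot z=z,\qquad\dot w=n\chi(|w|)\,w+\eta.
\]
It is tangent to $C_1$ outside $K_1$. It points out of both faces of $K_1$ and out of the face $|z|=a'$ of $V$. Also $\dot w'=nw'-n(1-\chi)w+\eta$, so on the face $|w'|=a'$ we have
\[
\re(\dot w'\,\overline{w'})\ \ge\ na'(a'-2b)-a'\sup|\eta|\ >\ 0
\]
for large $n$. Along trajectories $|z|$ grows exponentially, and so does $|w|$ wherever $|w|\ge2b$. Every trajectory in $V\setminus\inte K_1$ therefore runs from $\partial K_1$ to $\partial V$. This proves the claim.

\step{3}{Recover the marking.}

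The flow carries the marking into the solid torus $\partial V\cap\{|w|\le b\}$. This solid torus has coordinates $w$ and $\phi=\arg w'$, the latter taken modulo $2\pi n$. Since $\arg z$ is constant along trajectories, the marking lies in a graph of the form
\[
\sin(\phi-\phi_0)=\im(we^{-i\phi_0})/a'.
\]
The slope of this graph is bounded independently of $n$, while $dw/d\phi=O(1/n)$ along $C_1\cap\partial V$. For large $n$, the linear isotopy from the graph to $\{\phi=\phi_0\}$ thus stays transverse to the link. It extends to an isotopy of the pair, and it moves the marking into a page $\{w'=\mathrm{const}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
A quasipositive surface is the limit of a sequence of marked pairs that starts with the empty surface in a ball, and in which each term is obtained from the last by at most one move. Start with the empty curve and apply Lemma~\ref{lem:stage} repeatedly, leaving $F$ unchanged in Step~1 when there is no move. We obtain stages $(K_j,C_j,\Pi_j)$ whose radii tend to infinity.

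Choose each approximation so close that the curves $C_j$ converge in $C^1$ near every $K_m$, and so that the later changes are too small to alter the isotopy type of the curve in $(K_m,K_{m-1})$. The limit $C$ is a closed $C^1$ submanifold of $\C^2$ with complex tangent spaces, hence a nonsingular complex curve. The pairs $(K_m,C\cap K_m)$ exhaust $(\C^2,C)$, and they agree with the given sequence up to collars and isotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:links}]
The squared distance from a generic point is a Morse function on a nonsingular complex curve. It is strictly subharmonic, so it has no local maxima. Thus complex curves are ribbon. The converse follows from Theorems~\ref{thm:qp} and~\ref{thm:realize}. The corollary follows because ribbon disks and pushed-in Seifert surfaces without closed components can be positioned without local maxima.
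\end{proof}

\section{A holomorphic exotic plane}\label{sec:exotic}

Our plane is a Bing double of a slice disk, with one of the two components traded for a Casson handle. Detecting exotic planes by an associated exotic $\R^4$ is the approach of \cite{Go2}.

Up to mirroring, the $(-3,-3,3)$ pretzel knot is $m(9_{46})$, whose standard ribbon disk $\Sigma$ can be taken to be Lagrangian \cite{Ch}. This knot is also a component of the Legendrian $R$-link in \cite[Example 3.2]{BZ}. Write
\[
B^4=X\cup(D^2\times\Sigma),
\]
where $X$ is the exterior of $\Sigma$. By Theorem~\ref{thm:BG} or its mirror image, there are a sign $s$ and a compact set $\mathcal K\subset\inte X$ that lies in no smooth $4$-ball in $\inte(X\cup CH^s)$.

\begin{lemma}\label{lem:seed}
Let $S_0=\{p,q\}\times\Sigma$ be two parallel copies of $\Sigma$ with opposite orientations. Then $(B^4,S_0)$ is diffeomorphic to a braided pair.
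\end{lemma}

\begin{proof}
Complete $\Sigma$ to a Lagrangian plane, parametrized by $x\in\R^2$ so that $|x|^2$ is the symplectization coordinate $e^t$ on its end. Take a Weinstein neighborhood compatible with this end. Let $g(x)=x_1\kappa(|x|)$, where $\kappa$ is positive, nondecreasing, constant near $0$, and equal to $|x|$ near infinity. Then $\partial g/\partial x_1>0$, and $g=e^t\cos\theta$ on the end. The graph of a small multiple of $dg$ is therefore a disjoint parallel Lagrangian plane with a conical end. Intersect both planes with a large ball, orient them oppositely, and apply Theorem~\ref{thm:BO}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
We apply Proposition~\ref{prop:casson} to $(B^4,S_0)$ and a single saddle.

\step{1}{Describe the saddle.}

Write $\Sigma=I\times I'$. Let $Y$ be $D^2\times I$ with a $3$-dimensional $1$-handle attached to its top face at $p$ and $q$. Let $\tau\subset Y$ be the arc formed by $\{p,q\}\times I$ and the core of this handle. Then
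\[
(N,S)=\big(X\cup(Y\times I'),\ \tau\times I'\big)
\]
is obtained from $(B^4,S_0)$ by attaching a band handle, and $S$ is a disk.

The exterior of $\tau$ in $Y$ is $T\times I$, where $T$ is a once-punctured torus. So the exterior of $S$ is $X\cup(T\times D^2)$, glued along $\partial T\times D^2$. Let $m$ be a meridian of $\tau$ in the bottom copy of $T$, and let $c$ be a dual curve in the top copy. Frame both by $T$. The circle $c$ runs once over the band handle, and we use it to complete the saddle.

We recall the standard diagram of $T\times D^2$ \cite[\S6.1]{GS}. It has two dotted circles, which form the Borromean rings together with the $0$-framed circle $\partial T\times\{0\}$. Their $0$-framed meridians are $m$ and $c$. We need two consequences.
\begin{enumerate}
\item A $2$-handle along $c$ erases one dotted circle and leaves an unlink. The exterior of $S$ becomes $B^4\natural(S^1\times B^3)$, with $m$ the standard circle. So the saddle produces the unknotted disk in $B^4$.
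\item A $(\pm1)$-framed $2$-handle along $m$ cancels the other dotted circle and leaves a Whitehead link. It turns $T\times D^2$ into a kinky handle with one kink and accessory circle $c$. The two framings give the two signs of kink.
\end{enumerate}

\step{2}{Construct the curve.}

Proposition~\ref{prop:casson} gives a Casson handle $CH$ on $c$, with kinks of both signs in every kinky handle, such that
\[
(\Omega,P)=\big(\inte(N\cup CH),\ \inte S\big)
\]
is quasipositive. By Theorem~\ref{thm:realize}, this pair is diffeomorphic to $(\C^2,C)$ for a nonsingular complex curve $C$. By (1) and Theorem~\ref{thm:freedman}, it is homeomorphic to $(\R^4,\R^2)$.

\step{3}{Show that the curve is smoothly knotted.}

Suppose that $(\Omega,P)$ is diffeomorphic to $(\R^4,\R^2)$. Then $\mathcal K$ lies in the interior of a smooth ball $\mathcal B\subset\Omega$ that meets $P$ in an unknotted disk. By compactness, $\mathcal B\subset\inte(N\cup\mathcal C)$ for some finite tower $\mathcal C\subset CH$.

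Remove from $N\cup\mathcal C$ a thin tubular neighborhood of $S$ that misses $X$ and restricts to a tubular neighborhood of $S\cap\mathcal B$ in $\mathcal B$. What remains of $\mathcal B$ is a copy of $S^1\times B^3$ containing $\mathcal K$. It meets the new boundary in a neighborhood of a meridian of $S$, which is the standard circle in $S^1\times S^2$. Attach a $2$-handle along this meridian with framing $\pm1$. For either framing, the copy of $S^1\times B^3$ becomes a smooth $4$-ball.

The meridian is isotopic to $m$. By (2), the ambient manifold is now $X$ with a tower attached, whose first stage has one kink and whose higher stages form $\mathcal C$. Choose the framing so that this first kink has sign $s$. Every kinky handle in the tower then has a kink of sign $s$, so the tower embeds in $CH^s$. After shrinking the ball slightly, we obtain a smooth $4$-ball in $\inte(X\cup CH^s)$ that contains $\mathcal K$. This contradicts the choice of $\mathcal K$.
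\end{proof}

\end{document}
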